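\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=.9in]{geometry}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}

\title{Non-concentration of the chromatic number of $G(n,1/2)$\\ for every large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi$ be the chromatic number of a uniformly random graph on $n$ vertices. Heckel, and then Heckel and Riordan, proved that $\chi$ has polynomially large fluctuations along some unspecified sequence of values of $n$. We show that this happens for every large $n$: no value is taken with probability greater than $n^{-1/4+o(1)}$. This answers, along the full sequence, a question going back to Erd\H{o}s and Bollob\'as. The exponent $1/4$ is the worst case predicted by the Zigzag Conjecture, and we prove the lower bound in that conjecture on nine tenths of each period of the zigzag.
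\end{abstract}

\section{Introduction}

The chromatic number of the random graph $G(n,1/2)$ is asymptotic to $n/(2\log_2 n)$, by a theorem of Bollob\'as~\cite{Bol88}. Its fluctuations are much less well understood. Shamir and Spencer~\cite{SS} proved that they are $O(\sqrt n)$, and Alon saved a factor of $\log n$ (see~\cite{Scott}). Erd\H{o}s, in his appendix to~\cite{AS}, and Bollob\'as~\cite{Bol04} asked for lower bounds, if only to rule out concentration on boundedly many values.

The first such bound is due to Heckel~\cite{Hec21}: intervals which contain the chromatic number with high probability must have length at least $n^{1/4-o(1)}$ for infinitely many $n$. Heckel and Riordan~\cite{HR} raised this to $n^{1/2-o(1)}$. Both proofs add up an inequality over a long range of $n$ and conclude that some term in the sum is large. They do not say which term, and they leave open the possibility that for many other $n$ the chromatic number is concentrated on one value.

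It is expected that this never happens. Indeed, the Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith, stated in~\cite{HR}, predicts fluctuations which oscillate between $n^{1/4+o(1)}$ and $n^{1/2+o(1)}$. Here we prove a lower bound of $n^{1/4-o(1)}$ for all $n$. To our knowledge, no diverging lower bound valid for all large $n$ was known.

The argument shares a theme with that of B\"aumler and Iyer~\cite{BI} for competing growth processes. They show that a bounded, monotone or unimodal functional cannot detect a head start given to one agent, because the head start is lost in the dispersion of a sum, and they combine this with a probability fixed by the symmetry between the agents. Our agents are the vertices. The head start is one extra independent set through a tagged vertex, and it is lost in the dispersion of the number of such sets. That a planted independent set is hard to detect is also the starting point of~\cite{Hec21,HR}. The new element is the monotone functional to which this is applied: the logarithm of the number of essentially different colourings. Symmetry between the vertices lets us bound its response to the head start from below at one given value of $n$.

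\subsection{Model description and main results}

Write $G_n$ for the random graph on $[n]$ in which pairs are edges independently with probability $1/2$. We prove the following.

\begin{thm}\label{thm:main}
As $n\to\infty$ through all integers,
\[
\max_k \P(\chi(G_n)=k)\le n^{-1/4+o(1)}.
\]
In particular $\Var\chi(G_n)\ge n^{1/2-o(1)}$, and $\P(\chi(G_n)\in I_n)\to0$ for every $\eps>0$ and all intervals $I_n$ of length $n^{1/4-\eps}$.
\end{thm}

For a finer statement, put
\[
\alpha_0(n)=2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1,
\]
let $\theta(n)$ be the fractional part of $\alpha_0(n)$, and let $\lambda(n)=\frac12\max\{\theta(n),1-\theta(n)\}$. The Zigzag Conjecture asserts that $\chi(G_n)$ is concentrated on $n^{\lambda(n)+o(1)}$ values, and that intervals of length $n^{\lambda(n)-\eps}$ have vanishing probability.

\begin{thm}\label{thm:zigzag}
Along the integers with $\theta(n)\ge1/10$, and along any sequence with $\theta(n)\to0$,
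\[
\max_k\P(\chi(G_n)=k)\le n^{-\lambda(n)+o(1)}.
\]
Along the integers with $\theta(n)<1/10$, the maximum is at most $n^{-3/10+o(1)}$.
\end{thm}

\begin{rmq}
We do not obtain the conjectured exponent when $\theta(n)$ tends to a point of $(0,1/10)$, and we prove nothing about the concentration half of the conjecture.
\end{rmq}

\begin{rmq}
Several of our tools have close precedents. The second moment method for colourings of $G_n$ was developed by Heckel~\cite{Hec18}, and optimal profiles and the constraints from partial colourings by Heckel and Panagiotou~\cite{HP}. Section~\ref{sec:profile} is a less precise version of their analysis which covers every $n$. Combining a weak second moment bound with concentration goes back to Frieze~\cite{Frieze}. Clustering and freezing of solutions are familiar from sparse random constraint problems~\cite{ACO,Molloy}. We prove all the versions that we need.
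\end{rmq}

\section{Proofs of results}

We use three results from the literature. These are the inequality~\cite{SS}
\begin{equation}\label{eq:SS}
\P(|\chi(G_n)-\E\chi(G_n)|\ge x)\le2e^{-x^2/(2n)},
\end{equation}
the asymptotics $\E\chi(G_n)\sim n/(2\log_2n)$ from~\cite{Bol88}, and Harris's inequality~\cite{Harris}, by which an increasing and a decreasing event are non-positively correlated under a product measure.

Fix $\theta\in(0,1]$. A sequence of integer triples $(n,b,k)$ with $n\to\infty$ is \emph{admissible} if
\[
\alpha_0(n)-1-b\to\theta\qquad\text{and}\qquad k=\E\chi(G_n)+O(n^{2/3}).
\]
Changing $n$ or $k$ by $O(\log n)$ preserves admissibility. Put $m=2/\ln2=2.885\ldots$ and $u=k\ln n$, so that $b\sim m\ln n$ and $u\sim n/m$. The \emph{index} of a vertex set $S$ is $b-|S|$. By Stirling's formula, the expected number $\mu_a=\binom na2^{-\binom a2}$ of independent $a$-sets satisfies, for fixed $j$,
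\begin{equation}\label{eq:mu}
\mu_{b-j}=n^{1+\theta+j+o(1)}.
\end{equation}
Call a pair $(\ell,\gamma)$ \emph{allowed} if
\[
\ell=0,\quad\theta\ge\tfrac1{10},\quad0<\gamma<\theta,
\qquad\text{or}\qquad
\ell=1,\quad0<\gamma<\min\{1,\theta+\tfrac9{10}\}.
\]
Both theorems reduce to the next statement.

\begin{prop}\label{prop:main}
Let $(\ell,\gamma)$ and $(\ell',\gamma')$ be allowed, and put $\omega=\gamma-(\theta+\ell)/2$. Along every admissible sequence,
\[
\P(\chi(G_n)=k)\le n^{-\omega+(\theta+\ell'-\gamma')+o(1)}.
\]
\end{prop}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:zigzag} from Proposition~\ref{prop:main}}

\begin{proof}
Since $\lambda(n)\ge1/4$, it is enough to prove Theorem~\ref{thm:zigzag}. Let $k$ be a most likely value of $\chi(G_n)$. Its probability is at least $1/n$, so $k=\E\chi(G_n)+O(n^{2/3})$ by~\eqref{eq:SS}. Passing to subsequences, we may assume that $\theta(n)$ converges. If the limit is positive, call it $\theta$ and take $b=\lfloor\alpha_0\rfloor-1$. If it is zero, take $\theta=1$ and $b=\lfloor\alpha_0\rfloor-2$. In both cases the sequence is admissible and $\lambda(n)\to\frac12\max\{\theta,1-\theta\}$.

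If $\theta\ge1/10$, take $\ell'=0$ and $\gamma'\uparrow\theta$. The choice $\ell=0$, $\gamma\uparrow\theta$ gives the bound $n^{-\theta/2+o(1)}$, and the choice $\ell=1$, $\gamma\uparrow1$ gives $n^{-(1-\theta)/2+o(1)}$. If $\theta<1/10$, take $\ell=\ell'=1$ and $\gamma=\gamma'\uparrow\theta+9/10$, which gives $n^{-3/10-\theta/2+o(1)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

From now on we work along an admissible sequence and write $G=G_n$. An event holds \emph{with very high probability} (w.v.h.p.) if its probability is $1-o(n^{-2})$. We start with the statement that a head start cannot be detected.

\begin{lem}\label{lem:plant}
Let $S$ be a fixed set of $a=b+O(1)$ vertices, and let $F$ be an isomorphism-invariant function of graphs with values in $[0,1]$. Then
\[
\big|\E[F(G)\mid S\text{ is independent}]-\E F(G)\big|\le n^{o(1)}\big(\mu_a^{-1/2}+n^{-1}\big).
\]
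\end{lem}

A \emph{colouring} will mean a partition of the vertices into at most $k$ independent sets, its \emph{classes}. Two colourings are \emph{distant} if they have fewer than $k/2$ classes in common. Let $T(G)$ be the largest size of a family of pairwise distant colourings. Then $T(G)\ge1$ exactly when $\chi(G)\le k$, and deleting edges cannot decrease $T$.

\begin{prop}\label{prop:clusters}
\begin{enumerate}[label=(\alph*)]
\item For every $\eta>0$, w.v.h.p.\ any two colourings have either at most $k/4$ or at least $(1-\eta)k$ classes in common.
\item If $(\ell,\gamma)$ is allowed, there is $c>0$ such that w.v.h.p., for all $t\le2n^\gamma$, any $t$ pairwise distant colourings together contain at least $ctk$ distinct classes of index $\ell$.
\end{enumerate}
\end{prop}

When (a) holds with $\eta\le1/10$, not being distant is an equivalence relation. We call its equivalence classes \emph{clusters}, and $T(G)$ is their number. Deleting a vertex $v$ changes the number of common classes of two partitions by at most two. Hence, if (a) holds in $G-v$, partitions which restrict to different clusters of $G-v$ are distant. If (a) also holds in $G$, then distant colourings of $G$ restrict to different clusters of $G-v$.

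The next proposition expresses the fact that a cluster is unlikely to have room for one more vertex.

\begin{prop}\label{prop:rigid}
There are random variables $M_v\ge0$, $v\in[n]$, such that, uniformly in $v$,
\[
\E[M_v\mid G-v]\le n^{-1+o(1)}\,T(G-v),
\]
and such that with probability $1-o(1/n)$ at least $n/3$ vertices satisfy $M_v\ge T(G)/4$.
\end{prop}

These three results are proved in Sections~\ref{sec:clusters}--\ref{sec:lemmas}. We first show how they fit together.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $T=T(G)$, $t=\lceil n^\gamma\rceil$ and $s=b-\ell$. As $\omega<1$, events of probability $o(1/n)$ may be ignored.

\begin{clm}\label{clm:drift}
For fixed $r\ge1$ and any vertex $v$,
\[
\P\big(T\le n^r,\ T(G-v)\ge2t(T+1)\big)\le n^{-\omega+o(1)}.
\]
\end{clm}

\begin{proof}
Let $F(G)=\ln(1+\min\{T(G),3n^r\})$. For an independent $s$-set $S$ of $G-v$, let $G^S$ be obtained from $G$ by deleting all edges between $v$ and $S$. Put
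\[
D=\sum_S\big(F(G^S)-F(G)\big).
\]
Every term is non-negative. For a fixed $s$-set $S\not\ni v$, Lemma~\ref{lem:plant} and~\eqref{eq:mu} give
\begin{align*}
\E D&\le\mu_s\big(\E[F\mid S\cup\{v\}\text{ is independent}]-\E[F\mid S\text{ is independent}]\big)\\
&\le n^{1+\theta+\ell+o(1)}\,n^{-(\theta+\ell)/2},
\end{align*}
where we used $\theta+\ell\le2$ and $F=O(\ln n)$.

Suppose that the event in the claim occurs and that $G-v$ satisfies Proposition~\ref{prop:clusters}. Fix $T$ pairwise distant colourings of $G$. Their restrictions miss at least $t(T+1)$ clusters of $G-v$. Pick one colouring from each of $t(T+1)$ such clusters, and divide these into $T+1$ groups of size $t$. Let $a_S\le T+1$ be the number of groups in which $S$ occurs as a class. By Proposition~\ref{prop:clusters}(b), $\sum_Sa_S\ge ctk(T+1)$.

A colouring of $G-v$ with class $S$ extends to $G^S$ by adding $v$ to $S$. Therefore $T(G^S)\ge T+a_S$, and
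\[
D\ge\sum_S\ln\Big(1+\frac{a_S}{T+1}\Big)\ge\sum_S\frac{a_S}{2(T+1)}\ge\frac{ctk}2=n^{1+\gamma+o(1)}.
\]
The claim follows from Markov's inequality.
\end{proof}

Let $p_r(n)=\P(1\le T(G_n)\le n^r)$. By Proposition~\ref{prop:rigid},
\[
\frac{p_r(n)}3\le\frac1n\sum_v\P\big(1\le T\le n^r,\ M_v\ge T/4\big)+o(1/n).
\]
On the $v$th event, either the event of Claim~\ref{clm:drift} occurs, or $T(G-v)<4tT$. In the second case $1\le T(G-v)\le(n-1)^{r+1}$ and $M_v\ge T(G-v)/(16t)$. Markov's inequality, conditionally on $G-v$, now gives
\[
p_r(n)\le n^{-\omega+o(1)}+n^{\gamma-1+o(1)}\,p_{r+1}(n-1).
\]
This holds along every admissible sequence, and $\gamma<1$. A bounded number of iterations thus yields
\begin{equation}\label{eq:few}
p_1(n)\le n^{-\omega+o(1)}.
\end{equation}
If $\chi(G-v)\le k<\chi(G)$, then $T=0$, and either $1\le T(G-v)\le n-1$ or the event of Claim~\ref{clm:drift} occurs. So
\begin{equation}\label{eq:boundary}
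\P(\chi(G-v)\le k<\chi(G))\le n^{-\omega+o(1)}.
\end{equation}

Finally put $s'=b-\ell'$, and let $N$ count the independent $s'$-sets $S$ with $\chi(G-S)\le k-1<\chi(G)$. Conditioning on $S$ being independent does not affect $G-S$, and can only lower $\chi(G)$. Hence, for a fixed $s'$-set $S$,
\[
\E N\le\mu_{s'}\,\P(\chi(G-S)\le k-1<\chi(G))\le\mu_{s'}\,s'\,n^{-\omega+o(1)}.
\]
Here we restored the vertices of $S$ one at a time, and applied~\eqref{eq:boundary}, with $k-1$ for $k$, to the largest of the $s'$ resulting terms. If $\chi(G)=k$, then every class of size $s'$ of every colouring is counted by $N$. If moreover $T>n$, then $N\ge n^{1+\gamma'-o(1)}$ unless Proposition~\ref{prop:clusters}(b) fails. Markov's inequality, \eqref{eq:mu} and~\eqref{eq:few} complete the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:clusters}}\label{sec:clusters}

We need some information on large independent sets and on the sizes of colour classes, which we state first and prove in Sections~\ref{sec:profile} and~\ref{sec:lemmas}.

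Put $\Lambda=\sqrt{\ln n}$ and $d=n\exp(-(\ln n)^{0.9})$. A \emph{$K$-block} is an independent set with index in $[-4,K]$. A set $S$ is \emph{isolated} if every vertex outside $S$ has more than $\Lambda$ neighbours in $S$.

\begin{lem}\label{lem:local}
For fixed $K\ge1$ there is an integer $C=O(K)$ such that the following hold w.v.h.p.
\begin{enumerate}[label=(\roman*)]
\item No independent set has index below $-4$.
\item For every $K$-block $S$, the $K$-blocks sharing more than $C$ vertices with $S$ cover at most $|S|+C$ vertices. If $S$ is isolated, they are all subsets of $S$.
\item Let $C'$ be any given constant. If $\mathcal S$ is a family of $K$-blocks, any two sharing at most $C'$ vertices, and no vertex lies in more than $d$ of them, then at least $\sum_{S\in\mathcal S}\binom{|S|}2-\Lambda|\mathcal S|$ distinct pairs lie inside members of $\mathcal S$.
\end{enumerate}
\end{lem}

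Let
\[
H(z)=m\big(z+(1-z)\ln(1-z)\big),\qquad0\le z\le1.
\]
This function is strictly convex, $H(0)=H'(0)=0$ and $H(1)=m$. Falling factorials satisfy
\begin{equation}\label{eq:falling}
(n)_{zn}=n^{zn}\exp\big(-nH(z)/m+O(\ln n)\big).
\end{equation}
Suppose that $zk$ disjoint sets with indices in $[-4,K]$ are given. Consider all families $\mathcal N$ of $wk$ further sets, $g_j$ of them of index $j\in[-4,K]$, which are disjoint from each other and from the given sets. Here $z+w\le1$. By~\eqref{eq:mu}, \eqref{eq:falling} and $g_j!\ge k^{g_j}e^{-k}$,
\begin{equation}\label{eq:count}
\sum_{\mathcal N}\prod_{S\in\mathcal N}2^{-\binom{|S|}2}\le\exp\Big(u\Big[\sum_j(\theta+j)\frac{g_j}k-H(z+w)+H(z)+o(1)\Big]\Big),
\end{equation}
uniformly for fixed $K$.

We now define the limiting distribution $\kappa=(\kappa_j)_{j\ge0}$ of the index of a class. Let $\rho\in(0,1)$ solve $H(\rho)=\theta\rho$. Put $w_j(y)=y^j2^{-\binom j2}$ and $W(y)=\sum_{j\ge0}w_j(y)$. The distributions $w(y)/W(y)$ increase with $y$ in the likelihood ratio order. Let $y_0$ give mean $m-\theta$. If $1/W(y_0)\le\rho$, let $\kappa=w(y_0)/W(y_0)$. Otherwise let $\kappa_0=\rho$ and $\kappa_j=Aw_j(y)$ for $j\ge1$, with $A$ and $y$ chosen to give total mass one and mean $m-\theta$. In that case the mean conditional on $j\ge1$ has decreased, so $y<y_0$ and $A>1/W(y_0)>\rho$. Thus in both cases
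\begin{equation}\label{eq:kappa}
\kappa_j=Aw_j(y)\ \ (j\ge1),\qquad\kappa_0=\min\{A,\rho\}\le1/W(y_0),\qquad y\le y_0.
\end{equation}
Put $z_J=\kappa_0+\dots+\kappa_J$ and $z_{-1}=0$. Let $\Gamma$ be the continuous function on $[0,1]$ with $\Gamma(0)=0$ and slope $\theta+j$ on $[z_{j-1},z_j]$. So $\Gamma(z)$ is the least value of $\sum_j(\theta+j)\nu_j$ over $0\le\nu\le\kappa$ of total mass $z$. Let $\Delta=\Gamma-H$, and note that $\Delta(0)=\Delta(1)=0$.

\begin{lem}\label{lem:numerics}
We have $\kappa_0\le1/8$ and $H'(\kappa_0)<\max\{\theta,1/10\}$. If $\theta<1/10$ then $\kappa_0\le1/35$. The function $\Delta$ is positive on $(0,1)\setminus\{\kappa_0\}$, and also at $\kappa_0$ if $\theta\ge1/10$.
\end{lem}

\begin{prop}\label{prop:profile}
For fixed $K$, w.v.h.p.\ every colouring has $(\kappa_j+o(1))k$ isolated classes of index $j$, for each $0\le j\le K$. The error term is deterministic.
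\end{prop}

Given $K$, write $\sigma^\circ$ for the set of isolated classes of a colouring $\sigma$ with index in $[0,K]$. We also use a simple fact about set systems.

\begin{lem}\label{lem:order}
Let $x>0$, and let $A_1,\dots,A_N$ be finite sets, any two sharing at most $2x$ elements, with $\sum|A_i|-|\bigcup A_i|>xN$. Then some subfamily can be listed as $A'_1,\dots,A'_t$ so that the numbers $y_i=|A'_i\cap\bigcup_{h<i}A'_h|$ satisfy $y_i\le6x$ and $\sum y_i>xt$.
\end{lem}

\begin{proof}
For a subfamily let $f=\sum|A|-|\bigcup A|$, and let $y(A)$ count the elements of $A$ lying in other members. Removing $A$ lowers $f$ by $y(A)$, and $\sum y(A)\le2f$. Take a minimal subfamily with $f>xt$, where $t$ is its size. Then $t\ge3$ and $f\le x(t-1)+2f/t$, so $f\le3xt$. Hence this family, and each of its non-empty subfamilies, has a member with $y(A)\le6x$. List such a member last and continue backwards. Then $\sum y_i=f>xt$.
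\end{proof}

Both parts of Proposition~\ref{prop:clusters} come from one estimate. For $\ell\in\{0,1\}$, let $\sigma^{(\ell)}$ consist of the members of $\sigma^\circ$ of index at least $\ell$, and put $z_*=z_{\ell-1}$.

\begin{clm}\label{clm:master}
Let $\ell\in\{0,1\}$, $\gamma\in[0,1)$ and $\delta>0$, and let $K$ be so large that $\Delta(z_K)<\delta$. W.v.h.p., every sequence of colourings $\sigma_1,\dots,\sigma_t$ with $t\le2n^\gamma$ satisfies
\begin{equation}\label{eq:master}
\sum_{i=1}^t\big[\Delta(z_*+x_i)-\Delta(z_*)-\gamma x_i\big]\le\delta t,
\qquad\text{where}\quad x_i=\frac1k\Big|\sigma_i^{(\ell)}\cap\bigcup_{h<i}\sigma_h^{(\ell)}\Big|.
\end{equation}
\end{clm}

\begin{proof}
If $\ell=1$, let $Y$ count the families of $(\kappa_0+o(1))k$ disjoint independent $b$-sets, with the error term of Proposition~\ref{prop:profile}. If $\ell=0$, let $Y=1$. By~\eqref{eq:count}, $\E Y\le\exp(u[\Delta(z_*)+o(1)])$. The event $\mathcal Y=\{Y\le n^3\E Y\}$ holds w.v.h.p.\ and is increasing in the edge set.

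Assume $\mathcal Y$ and the conclusions of Lemma~\ref{lem:local} and Proposition~\ref{prop:profile}, and suppose that~\eqref{eq:master} fails. Split $\sigma_i^\circ$ into three families: $\mathcal R_i=\sigma_i^\circ\setminus\sigma_i^{(\ell)}$, the $x_ik$ classes $\mathcal O_i$ counted in~\eqref{eq:master}, and the new classes $\mathcal N_i$. Distinct isolated blocks share at most $C$ vertices, and each vertex lies in at most $t\le d$ of our classes. So Lemma~\ref{lem:local}(iii) applies. It shows that the new classes contain at least $\sum_i\sum_{S\in\mathcal N_i}\binom{|S|}2-\Lambda tk$ distinct pairs which lie in no member of any $\mathcal R_i$.

We take a union bound over all deterministic systems $(\mathcal R_i,\mathcal O_i,\mathcal N_i)_{i\le t}$ with these properties. Let $\mathcal A$ be the event that all members of the $\mathcal R_i$ are independent. By Harris's inequality, applied conditionally on $\mathcal A$, the probability that $\mathcal Y$ holds and all sets in the system are independent is at most
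\[
\P(\mathcal A\cap\mathcal Y)\,2^{\Lambda tk}\prod_i\prod_{S\in\mathcal N_i}2^{-\binom{|S|}2}.
\]
Note that $\Lambda k=o(u)$. Fix the number of sets of each index in each family; there are $n^{O(t)}$ ways to do so. Given the $\mathcal R_i$, we sum successively over $\mathcal O_i$ and $\mathcal N_i$. There are at most $\binom{tk}{x_ik}\le\exp(u[\gamma x_i+o(1)])$ choices for $\mathcal O_i$. By~\eqref{eq:count} and the extremal property of $\Gamma$, the sum over $\mathcal N_i$ contributes at most
\[
\exp\big(u[\Gamma(z_K)-\Gamma(z_*+x_i)-H(z_K)+H(z_*+x_i)+o(1)]\big).
\]
Lastly, the sum of $\P(\mathcal A\cap\mathcal Y)$ over all $(\mathcal R_i)_{i\le t}$ is at most $\E[Y^t\mathbf 1_{\mathcal Y}]\le(n^3\E Y)^t$. The total is at most
\[
\exp\Big(u\sum_i\big[\Delta(z_*)+\gamma x_i-\Delta(z_*+x_i)+\Delta(z_K)+o(1)\big]\Big)\le e^{-ut(\delta-\Delta(z_K)-o(1))}.
\]
Summing over $t$ proves the claim.
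\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clusters}]
We may assume $\eta<1/100$. Apply the claim with $\ell=0$, $\gamma=0$ and $t=2$. Any two colourings satisfy $\Delta(x)\le2\delta$, where $x=|\sigma_1^\circ\cap\sigma_2^\circ|/k$. At most $(1-z_K+o(1))k$ common classes are not counted here. Taking $\delta$ small and $K$ large, we see that $|\sigma_1\cap\sigma_2|/k$ is within $\eta$ of a zero of $\Delta$. By Lemma~\ref{lem:numerics}, this proves (a).

For (b), we first check that for every $\eta>0$ and all large $K$, w.v.h.p.\ distant colourings satisfy
\begin{equation}\label{eq:pair}
|\sigma_1^{(\ell)}\cap\sigma_2^{(\ell)}|\le\eta k.
\end{equation}
For $\theta\ge1/10$ we have just shown this. If $\theta<1/10$, then $\ell=1$, and we know that the left side is $xk$ with $x\le1/20$. On $(\kappa_0,1/10]$ the slope of $\Delta$ is at least $1-H'(1/10)>1/2$. So the claim with $\ell=1$, $\gamma=0$, $t=2$ gives $x\le4\delta$, and~\eqref{eq:pair} follows.

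The right derivative of $\Delta$ at $z_*$ is $\theta+\ell-H'(z_*)$, which exceeds $\gamma$ by Lemma~\ref{lem:numerics}. Choose $c'>0$ and $0<\eta<\kappa_\ell/2$ such that
\[
\Delta(z_*+x)-\Delta(z_*)-\gamma x\ge c'x\qquad\text{for }0\le x\le6\eta.
\]
Take $\delta=c'\eta$ and $K$ large. Let $\sigma_1,\dots,\sigma_t$ be pairwise distant. If $\sum|\sigma_i^{(\ell)}|-|\bigcup\sigma_i^{(\ell)}|>\eta kt$, then~\eqref{eq:pair} and Lemma~\ref{lem:order} produce a sequence violating~\eqref{eq:master}. So there are at most $\eta kt$ repetitions, and the number of distinct classes of index $\ell$ is at least $(\kappa_\ell-\eta-o(1))kt$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rigid}}

Fix a large $K$, and put $\eta=1-z_K$ and $\zeta=\sqrt\eta$. By~\eqref{eq:kappa}, $0<\zeta\le2^{-K^2/5}$ for large $K$. In this section a \emph{block} is a $(K+1)$-block, and $C=O(K)$ is the corresponding constant from Lemma~\ref{lem:local}.

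A colouring with spare colours can be altered anywhere, so we represent clusters by locally optimal objects instead. A family $\cP$ of blocks of a graph is \emph{stable} if its members are maximal independent sets, and
\begin{enumerate}[label=(S\arabic*)]
\item each member has at least $b/4$ vertices lying in no other member;
\item each block of the graph has at most $b/2$ vertices not covered by $\cP$.
\end{enumerate}

\begin{clm}\label{clm:stable}
W.v.h.p., for every colouring $\sigma$ there is a stable family of at most $2k$ blocks which includes at least $(1-7\eta)k$ classes of $\sigma$.
\end{clm}

\begin{proof}
Start from $\cP=\sigma^\circ$, whose members are maximal because they are isolated. If a member violates (S1), remove it. If a block violates (S2), add a maximal independent set containing it; this is a block by Lemma~\ref{lem:local}(i). Each step increases $|\bigcup\cP|-\frac38b|\cP|$ by at least $b/8$. This quantity starts at $(\frac58(1-\eta)+o(1))n$ and never exceeds $(\frac58+o(1))n$. So the process stops within $(5\eta+o(1))k$ steps.
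\end{proof}

Say that a colouring $\sigma$ of $G$ \emph{holds} $v$ if every stable family of $G-v$ that includes at least $(1-9\eta)k$ classes of $\sigma$ has a member containing no neighbour of $v$.

\begin{clm}\label{clm:held}
W.v.h.p.\ every colouring holds at least $n/2$ vertices.
\end{clm}

\begin{proof}
Assume the conclusions of Lemma~\ref{lem:local} and Proposition~\ref{prop:profile}, and suppose that $\sigma$ is a counterexample. For each vertex $v$ that is not held, fix a family $\cP_v$ witnessing this, and let
\[
\mathcal D_v=\{S\in\sigma^\circ:S\setminus\{v\}\notin\cP_v\}.
\]
Then $|\mathcal D_v|\le9\eta k\le\zeta k$. If the class of $v$ is in $\sigma^\circ$, it belongs to $\mathcal D_v$. So the $\mathcal D_v$ together contain at least $k/3$ classes, and we can choose a set $V_0$ of such vertices for which $\mathcal D=\bigcup_{v\in V_0}\mathcal D_v$ has between $\zeta k$ and $2\zeta k$ members. Let $U$ be the set of vertices not covered by $\sigma^\circ\setminus\mathcal D$. Then $|U|\le3\zeta n$.

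For $v\in V_0$, call $R\in\cP_v$ \emph{foreign} if it is not of the form $S\setminus\{v\}$ with $S\in\sigma^\circ$. A foreign $R$ meets each $S\in\sigma^\circ$ in at most $C$ vertices. Indeed, otherwise $R\subseteq S\setminus\{v\}$ by Lemma~\ref{lem:local}(ii), with equality by maximality. By (S1), $R$ has at least $b/4$ vertices in $U$. If $S\in\mathcal D_v$, then (S2), applied to $S\setminus\{v\}$, shows that at least $b/2-K-1$ vertices of $S$ are covered by $\cP_v$, necessarily by foreign members.

Foreign sets therefore cover at least $(1/2-o(1))\zeta n$ vertices. By Lemma~\ref{lem:local}(ii), a maximal family of foreign sets with pairwise intersections at most $C$ has at least $(1/2-o(1))\zeta k$ members. Keep $\lceil2\zeta k/5\rceil$ of them. Only $n^{o(1)}$ vertices lie in more than $d/2$ of these sets. Any $C+1$ such vertices lie together in at most one set, so only $n^{o(1)}$ sets contain more than $C$ of them. Discard those sets, and delete these vertices from the others. We are left with at least $\lceil\zeta k/3\rceil$ independent sets of index at most $K+1+C$, each with at least $b/5$ vertices in $U$. Keep exactly that many. Lemma~\ref{lem:local}(iii), with $K+1+C$ for $K$, applies to these sets together with $\sigma^\circ$.

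We bound the expected number of such configurations. By the last observation, it costs only a factor $2^{2\Lambda k}=e^{o(u)}$ to multiply the probabilities of the individual sets. By~\eqref{eq:count}, the choice of $\sigma^\circ$ contributes at most $\exp(u[\Delta(1-\eta)+o(1)])$, and $\Delta(1-\eta)\le m\eta(1-\ln\eta)$. There are at most $2^k$ choices of $\mathcal D$. Each additional set contributes at most
\[
n^{O(K)}\,2^{b+4}\,(3\zeta)^{b/5}\le1/n
\]
if $K$ is large, since $\zeta\le2^{-K^2/5}$. The expectation is thus at most
\[
\exp\big(u[m\eta(1-\ln\eta)-\sqrt\eta/3+o(1)]\big),
\]
which is exponentially small for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Put $M_v=0$ unless $G-v$ satisfies Claim~\ref{clm:stable} and Proposition~\ref{prop:clusters}(a) with the present $\eta$. If it does, choose one colouring in each of its clusters, and a stable family for it as in Claim~\ref{clm:stable}, by a rule depending only on $G-v$. Let $M_v$ count the clusters whose family has a member containing no neighbour of $v$. Then
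\[
\E[M_v\mid G-v]\le T(G-v)\cdot2k\cdot2^{-(b-K-1)}=n^{-1+o(1)}T(G-v).
\]

With probability $1-o(1/n)$, all the graphs $G-v$ have these two properties, and $G$ satisfies Proposition~\ref{prop:clusters}(a) and Claim~\ref{clm:held}. Fix $T(G)$ pairwise distant colourings of $G$. They restrict to different clusters of $G-v$. If $\sigma$ is one of them, the stable family of the corresponding cluster includes at least $(1-8\eta)k-1$ classes of $\sigma$. So $M_v$ is at least the number of these colourings that hold $v$. That number is at most $T(G)$, and its average over $v$ is at least $T(G)/2$. Hence it is at least $T(G)/4$ for at least a third of the vertices.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:profile}}\label{sec:profile}

Put $d_a=a!\,2^{\binom a2}$ and $q=d_b/d_{b-1}=b2^{b-1}$. For every integer $j<b$ we have $d_{b-j}\ge d_bq^{-j}2^{\binom j2}$, where $\binom j2=j(j-1)/2$. For fixed $j$ the ratio of the two sides tends to one. For an integer $g$ and a probability vector $\nu$, define
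\[
\Phi(g)=\ln n!-g\ln(g/e)-g\ln d_b+(bg-n)\ln q,\qquad I(\nu)=\sum_j\nu_j\ln\big(\nu_j2^{\binom j2}\big).
\]
The function $I$ is convex and bounded below. Let $Z$ count the partitions of $[n]$ into $g$ independent sets, of which $g_j=\nu_jg$ have index $j$. Then $\sum jg_j=bg-n$, so
\begin{equation}\label{eq:first}
\E Z=\frac{n!}{\prod_jg_j!\,d_{b-j}^{\,g_j}}\le e^{\Phi(g)-gI(\nu)}.
\end{equation}
If the indices are bounded, this is an equality up to a factor $e^{o(g)}$.

Uniformly in $1\le g<n$, we have $\Phi(g+1)-\Phi(g)\sim\frac12b^2\ln2$. When $b-n/g$ is bounded, \eqref{eq:mu} and $q=n^{2+o(1)}$ give $\Phi(g)/n=(\theta+b-n/g)/m-1+o(1)$. Since $\Phi$ is increasing,
\begin{equation}\label{eq:mean}
\Phi(g)=o(n)\quad\text{implies}\quad b-n/g\to m-\theta.
\end{equation}

\begin{clm}\label{clm:threshold}
Uniformly in $g\le k$, we have $\Phi(g)\le gI(\kappa)+o(k)$.
\end{clm}

\begin{proof}[Proof of Proposition~\ref{prop:profile}, given Claim~\ref{clm:threshold}]
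By Lemma~\ref{lem:local}(i) we need only consider colourings with all indices at least $-4$. There are $e^{O(\ln^2n)}$ possible pairs $(g,\nu)$. So, by~\eqref{eq:first}, w.v.h.p.\ every colouring satisfies $gI(\nu)\le\Phi(g)+\sqrt n$. Together with the claim, this shows that $\Phi(g)$ and $\Phi(k)$ are both $O(k)$. Hence $g\sim k$ and $I(\nu)\le I(\kappa)+o(1)$, and by~\eqref{eq:mean} the mean of $\nu$ is $m-\theta+o(1)$.

By~\eqref{eq:count} with $z=0$ and Markov's inequality, w.v.h.p.\ there are at most $o(k)$ disjoint independent sets of negative index, and at most $(\rho+o(1))k$ of index zero. So we may replace $\nu$ by its normalised restriction to $j\ge0$, changing $I(\nu)$ and the mean by $o(1)$. Now~\eqref{eq:kappa} gives
\[
I(\nu)-I(\kappa)=\sum_j\nu_j\ln\frac{\nu_j}{\kappa_j}+(\kappa_0-\nu_0)\ln\frac A{\kappa_0}+\ln y\sum_jj(\nu_j-\kappa_j).
\]
The last term is $o(1)$. The middle term vanishes unless $\kappa_0=\rho<A$, in which case it is at least $-o(1)$. So the relative entropy tends to zero, and $\nu\to\kappa$ uniformly over colourings.

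It remains to show that, for each $\delta>0$, w.v.h.p.\ no colouring has $\lceil\delta k\rceil$ non-isolated classes of index at most $K$. The expected number of colourings under consideration is $e^{O(k)}$. Given one, there are at most $2^kn^{\lceil\delta k\rceil}$ ways to choose such classes $S_i$ and vertices $v_i\notin S_i$ witnessing that they are not isolated. Each set of pairs $\{v_i\}\times S_i$ has at most one pair in common with all the others together, because $v_i$ lies in only one class. So the conditional probability that every $v_i$ has at most $\Lambda$ neighbours in $S_i$ is at most $n^{-(2-o(1))\delta k}$. The union bound is exponentially small.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:threshold}]
Fix $\eps>0$. We first perturb $\kappa$. Move the mass of a far tail to two adjacent integers, keeping its mean. Then mix in a small multiple of the distribution on two adjacent integers with mean $m-\theta$. We obtain $\kappa'$, supported in some $[0,K]$, with mean $m-\theta$, with $I(\kappa')\le I(\kappa)+\eps$ and with $\kappa'_0<\kappa_0$. Let $\widetilde\Gamma$ be defined from $\kappa'$ as $\Gamma$ was from $\kappa$. Since
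\[
\Gamma(z)=\sup_x\Big[xz-\sum_j\kappa_j(x-\theta-j)^+\Big],
\]
Jensen's inequality gives $\widetilde\Gamma\ge\Gamma$. The inequality is strict at $\kappa_0$, as $\kappa_0'<\kappa_0$. By Lemma~\ref{lem:numerics},
\begin{equation}\label{eq:strict}
\widetilde\Gamma>H\quad\text{on }(0,1).
\end{equation}
Let $g$ be the least positive integer with $\Phi(g)\ge g(I(\kappa)+3\eps)$. Then $b-n/g\to m-\theta$, as in~\eqref{eq:mean}. So we can choose integers $g_j=(\kappa'_j+o(1))g\ge0$, $0\le j\le K$, with $\sum g_j=g$ and $\sum(b-j)g_j=n$. The corresponding count $Z$ has $\E Z\ge e^{\eps g}$. We will show that, for some $c>0$,
\begin{equation}\label{eq:second}
\E Z^2/(\E Z)^2\le\exp(n^{1-c}).
\end{equation}
Then $\P(\chi(G)\le g)\ge\exp(-n^{1-c})$, so~\eqref{eq:SS} and admissibility give $k\le g+o(n/\ln^3n)$. As $\Phi$ has increments $O(\ln^2n)$, it follows that $\Phi(g')\le g'(I(\kappa)+3\eps)+o(k)$ for all $g'\le k$. Since $\eps$ is arbitrary, this proves the claim.

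Fix a partition $\sigma$ with the given class sizes. Let $e(S)$ count the pairs in $S$ that lie inside a class of $\sigma$. The left side of~\eqref{eq:second} is the average of $\prod_{S\in\sigma'}2^{e(S)}$ over all partitions $\sigma'$ with these sizes. Call $S$ \emph{heavy} if $|S\cap S_0|\ge0.9b$ for some $S_0\in\sigma$, its \emph{parent}, and \emph{light} otherwise.

\emph{Light classes.} For a uniform partition of any $U\subseteq[n]$ into parts of prescribed sizes at most $b$,
\begin{equation}\label{eq:light}
\E\Big[\prod_S2^{e(S)}\,\mathbf 1\{\text{all parts are light}\}\Big]\le\exp(n^{0.96}).
\end{equation}
If $|U|<n^{0.95}$, the bound $2^{b|U|}$ suffices. Otherwise, label the parts and bound the random variable by
\[
\prod_S\prod_{S_0\in\sigma}\Big(1+\sum_{B\subseteq S_0,\ 2\le|B|<0.9b}2^{\binom{|B|}2}\mathbf 1\{B\subseteq S\}\Big).
\]
The probability that $M$ given vertices fall in prescribed parts is at most $b^M/(|U|)_M\le(3b/|U|)^M$. Expanding the product, the expectation is at most
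\[
\exp\Big(n^2\sum_{2\le r<0.9b}\big(3b^22^{r/2}/|U|\big)^r\Big)\le\exp(n^{0.1+o(1)}).
\]
Here we used that the base of the $r$th term is at most $n^{-0.95+o(1)}$ for $r\le50$, and at most $n^{-0.05+o(1)}$ throughout.

\emph{Heavy classes.} Suppose that a heavy set arises from a given parent by removing $i$ vertices and adding $i'$ others. There are at most $b^in^{i'}$ such sets, and each has $\binom{|S|}2-e(S)\ge0.9bi'$. Summing over them,
\begin{equation}\label{eq:heavy}
\sum_S2^{e(S)-\binom{|S|}2}\le b^in^{-i'/2}.
\end{equation}
Let the heavy classes of $\sigma'$ cover $zn$ vertices. Fix $\eta>0$ so small that $n^{K+5}\eta^{b-K}\le1/2$ for large $n$.

\emph{The case $z>1-\eta$.} The contribution to~\eqref{eq:second} is $(\E Z)^{-1}\sum_{\sigma'}\prod_{S\in\sigma'}2^{e(S)-\binom{|S|}2}$. Suppose that there are $r$ light classes. Heavy classes have distinct parents, so exactly $r$ classes of $\sigma$ are not parents, and these can be chosen in at most $g^r$ ways. Counting vertices shows that $\sum i\le\sum i'+Kr$, where the sums run over heavy classes. Multiplying by $b^{3(Kr+\sum i'-\sum i)}\ge1$ and using~\eqref{eq:heavy}, we find that the heavy classes contribute at most
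\[
b^{3Kr}\Big(\sum_{i,i'\ge0}b^{-2i}(b^3n^{-1/2})^{i'}\Big)^g=b^{3Kr}e^{o(g)}.
\]
The light classes lie in the remaining set of at most $\eta n$ vertices. By~\eqref{eq:light} and~\eqref{eq:mu} they contribute at most $e^{o(g)}(n^{K+3}\eta^{b-K})^r$. Summing over $r$ gives $e^{o(g)}/\E Z\le1$.

\emph{The case $z\le1-\eta$.} Suppose that $h_j$ classes of index $j$ are heavy. A given collection of such classes occurs in a proportion $\prod_j(b-j)!^{h_j}(g_j)_{h_j}/(n)_{zn}$ of the partitions. Since $i\le i'+K$ in~\eqref{eq:heavy}, the sum of $2^{e(S)}$ over heavy sets of index $j$ is at most $n^{1+o(1)}2^{\binom{b-j}2}$. By~\eqref{eq:mu}, \eqref{eq:falling} and~\eqref{eq:light}, the contribution is at most
\[
\exp\big(2n^{0.96}+nH(z)/m\big)\prod_j\binom{g_j}{h_j}n^{-(\theta+j-o(1))h_j}.
\]
There is $c_1>0$ such that $nH(z)/m\le(1-c_1)\ln n\sum_j(\theta+j)h_j$. For small $z$ this holds because $H(z)=O(z^2)$ and $\theta>0$, and for other $z$ it follows from~\eqref{eq:strict} by compactness. The sum over all $(h_j)$ is therefore at most $\exp(2n^{0.96})(1+n^{-c_1\theta/2})^g$. This proves~\eqref{eq:second}.
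\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:plant}, \ref{lem:local} and~\ref{lem:numerics}}\label{sec:lemmas}

Let $a,a'=b+O(1)$. Given that a fixed $a$-set is independent, the expected number of independent $a'$-sets meeting it in exactly $r$ vertices is $N(r)=\binom ar\binom{n-a}{a'-r}2^{\binom r2-\binom{a'}2}$. Since $2^b=n^{2+o(1)}$,
\begin{equation}\label{eq:overlap}
\begin{aligned}
N(r)&\le\mu_{a'}\big(n^{-1+o(1)}2^{r/2}\big)^r\le\mu_{a'}n^{-r/3}&&(r\le b/2),\\
N(r)&\le n^{o(1)}\big(n^{1+o(1)}2^{-(a'+r)/2}\big)^{a'-r}\le n^{o(1)-(a'-r)/3}&&(r>b/2).
\end{aligned}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Let $X$ count the independent $a$-sets. By symmetry, the conditional expectation equals $\E[FX]/\mu_a$. It therefore differs from $\E F$ by at most $\sqrt{\Var X}/\mu_a$. By~\eqref{eq:overlap},
\[
\Var X\le\mu_a\sum_{r=2}^aN(r)\le n^{o(1)}(\mu_a^2n^{-2}+\mu_a).\qedhere
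\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Part (i) holds because $\mu_{b+5}\le n^{-3+o(1)}$.

For (ii), by~\eqref{eq:overlap} the expected number of pairs of $K$-blocks with $|S\cap S'|>C$ and $|S\setminus S'|>C$ is at most $n^{O(K)-C/3}$. The expected number of $K$-blocks $S$ for which $C$ outside vertices each have at most $\Lambda$ neighbours in $S$ is at most $n^{O(K)}(n^{-1+o(1)})^C$. For a suitable $C=O(K)$, w.v.h.p.\ neither configuration occurs. Then $|S\cap S'|>C$ implies that every vertex of $S'\setminus S$ has at most $C\le\Lambda$ neighbours in $S$. Both assertions follow.

For (iii), apply Lemma~\ref{lem:order}, with $x=\Lambda$, to the sets of pairs inside the members of a counterexample. We get blocks $S_1,\dots,S_t$ such that $S_i$ has $y_i\le6\Lambda$ pairs in earlier blocks, and $\sum y_i>\Lambda t$. The pairs in earlier blocks form a graph of maximum degree at most $(b+4)d$. A graph with $y_i$ edges contains a forest with $r=\lceil\sqrt{y_i}\,\rceil$ edges. List the vertices of a random $a$-set in random order, choose a forest on the $a$ positions, and expose the vertices along it. This shows that the proportion of $a$-sets which can serve as $S_i$ is at most
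\[
\Big(\frac{a^2(b+4)d}{n-a}\Big)^r\le\exp\big(-\tfrac12\sqrt{y_i}\,(\ln n)^{0.9}\big).
\]
Given that the earlier blocks are independent, $S_i$ is independent with probability $2^{y_i-\binom a2}$. Moreover $\sum\sqrt{y_i}\ge\sum y_i/\sqrt{6\Lambda}\ge t\sqrt{\Lambda/6}$. Summing over the sizes and the $y_i$, the expected number of such sequences of length $t$ is at most $\exp(t[O(\ln n)-\frac15(\ln n)^{1.15}])$. The sum over $t\ge1$ is $o(n^{-2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:numerics}]
Summing the series, in which $w_{j+1}/w_j=y2^{-j}$, gives the following values to the accuracy shown.
\[
\begin{array}{c|cccc}
y&2.4&3.4&4.5&6\\\hline
W(y)&8.61&17.67&35.50&81.41\\
\text{mean of }w(y)/W(y)&1.840&2.295&2.682&3.089
\end{array}
\]
The mean at $y_0$ is $2.885\ldots-\theta$. So $2.4\le y_0\le6$ always, $y_0\ge3.4$ if $\theta\le1/2$, and $y_0\ge4.5$ if $\theta\le1/5$. In these three cases~\eqref{eq:kappa} gives $\kappa_0\le1/8$, $1/17$ and $1/35$. Correspondingly, $H'(\kappa_0)\le m\kappa_0/(1-\kappa_0)$ is less than $1/2$, $1/5$ and $1/10$. Hence
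\[
m\kappa_0\le H'(\kappa_0)<\max\{\theta,1/10\}.
\]
We have $\Delta(\kappa_0)\ge0$ because $\kappa_0\le\rho$. The inequality is strict if $\theta\ge1/10$, since then $H(\kappa_0)\le\kappa_0H'(\kappa_0)<\theta\kappa_0$. As $\Delta$ is strictly concave on each $[z_{J-1},z_J]$, it remains to prove that $\Delta(z_J)>0$ for $J\ge1$.

Suppose that $z_J\le1/2$. For $z\ge\kappa_0$ we have $\Delta(z)\ge(1+\theta)z-\kappa_0-H(z)$. The right side is concave and is non-negative at $\kappa_0$. At $1/2$ it exceeds $0.057+\theta/2-\kappa_0>0$. So $\Delta(z_J)>0$.

Suppose instead that $w=1-z_J<1/2$, and let $\bar\jmath$ be the mean of $\kappa$ conditioned on $j>J$. Then
\[
\Delta(z_J)=w\big[m(1-\ln w)-\theta-\bar\jmath\,\big].
\]
We compare with $y=6$. There the mean conditional on $j\ge3$ is less than $3.72$, the probability of $j\ge4$ conditional on $j\ge1$ is less than $3/8$, and $w_{j+1}/w_j\le3/8$ for $j\ge4$. Thus for $J\in\{1,2\}$,
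\[
\theta+\bar\jmath<4.72<m+2<m(1-\ln w).
\]
For $J\ge3$ we have $w\le(3/8)^{J-2}$ and $\bar\jmath\le J+1.6$, so
\[
m(1-\ln w)\ge2.88+2.82(J-2)>J+2.6\ge\theta+\bar\jmath.\qedhere
\]
\end{proof}

\end{document}
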